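\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T_\delta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\sn}[1]{[\![#1]\!]}

\begin{document}
\title[Long water waves over rough bottoms]{Three-Dimensional Long Water Waves over Rough Bottoms: the Boussinesq Approximation and a Sharp Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

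\begin{abstract}
We study three-dimensional gravity water waves of amplitude $\e$ and wavelength $1/\delta$ over a periodic bottom whose height and period are comparable to the depth. No regularity of the bottom is assumed. For spatially periodic waves we find two regimes, according to the Stokes number $S=\e/\delta^2$. If $1\le S\le|\log\delta|$, well-prepared waves exist with uniform bounds on the nonlinear time scale $1/(\e\delta)$, and they are approximated by a homogenized Boussinesq system. If $S\gg|\log\delta|$, the uniform bounds fail, even for a trigonometric bottom and for data that are smooth and prepared to any order: a fixed Sobolev norm can exceed any given power of $1/\delta$ at a time $o(1/(\e\delta))$. The first result also holds for waves that vanish at infinity, when $1\le S\le|\log\delta|^{1/2}$.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Generalities}

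We consider a three-dimensional layer of ideal, incompressible, irrotational fluid moving under gravity. The variations of the bottom are as high as the depth and as short as the depth, which we take as the unit of length. The waves have amplitude $\e$ and wavelength $1/\delta$. Their nonlinear evolution takes place on the time scale $1/(\e\delta)$, which is the time $1/\e$ of the usual long-wave variables.

Bona, Colin and Lannes (\cite{BCL}, 2005) proved error estimates for Boussinesq systems over flat bottoms, and Chazel (\cite{Ch}, 2007) extended them to uneven bottoms. For variations of order one, Chazel's estimates reach the long time scale only for very gentle slopes, and they assume that the water waves exist that long. Alvarez-Samaniego and Lannes (\cite{AL}, 2008) proved long time existence for small variations. M\'esognon-Gireau (\cite{Me}, 2017) allowed large variations in the presence of surface tension, and Fradin and Melinand (\cite{FM}, 2026) recently obtained large-time existence without it. To our knowledge, all these results need a bottom that is smooth on the scale of the wavelength.

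Less is known when the bottom varies on the scale of the depth. Effective long-wave equations were derived formally by Rosales and Papanicolaou (\cite{RP}, 1983) and, in three dimensions as well, by Craig, Guyenne, Nicholls and Sulem (\cite{CGNS}, 2005). Craig, Lannes and Sulem (\cite{CLS}, 2012) and Gloria and Lee (\cite{GL}, 2026) proved consistency results for rough bottoms of small height. The latter authors stress the lack of a stability estimate that is uniform in the roughness. Rigorous limits are known for a periodic model equation \cite{BDS} and for linear waves over a discontinuous bottom \cite{Pa}. The Cauchy theory of Alazard, Burq and Zuily \cite{ABZ2} allows arbitrary bottoms. However, its estimates involve the gradient of the velocity, which is here of size $\e$ instead of $\e\delta$.

We show that the answer in three dimensions depends on the Stokes number $S=\e/\delta^2$. For spatially periodic waves the threshold is $S\sim|\log\delta|$.
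\begin{itemize}
\item Below the threshold, and in particular in the Boussinesq regime $S=1$, well-prepared waves over any periodic bottom exist up to time $T/(\e\delta)$. They follow a homogenized Boussinesq system with relative error $O(\delta)$ (Theorem \ref{thm1}).
\item Above the threshold, uniform bounds on this time scale are false, even with an arbitrary finite loss of derivatives and of powers of $\delta$ (Theorem \ref{thm2}). So the large-time theory for slowly varying bottoms does not extend to rough ones.
\end{itemize}

Both results have the same explanation. Short waves riding on the long wave keep their wave action, and their frequency changes as the surface is stretched. Over a rough bottom, the Stokes drift of the long wave stretches the surface at the rate $\e^2/\delta$. The total stretching is thus $e^{O(TS)}$, which is a power of $1/\delta$ up to the threshold.

Several ideas are borrowed. The use of time derivatives to measure slowness goes back to Kreiss \cite{Kr}; see \cite{BM,Me} for topography. Wave action and the steepening of ripples by currents are classical in physics \cite{LS,BG}, and the corresponding Sobolev level is used in \cite{AIT}. Approximate solutions of high order are used as in \cite{Gr}. The positive commutator argument of the last section is in the spirit of \cite{Ma,LMMT}.

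\subsection*{Presentation and formulation of the problem}

Gravity is normalized to one. The fluid occupies $\{-h(x)<z<\eta(t,x)\}$, $x\in\R^2$. The function $h$ is $2\pi\mathbb Z^2$-periodic and lower semicontinuous, with $0<h_0\le h\le h_1$. Steps and vertical walls are allowed. The waves are defined either on the plane $\R^2$ or on the torus $\T=(\R/2\pi\delta^{-1}\mathbb Z)^2$, with $1/\delta\in\mathbb N$. We always assume that $\delta$ is small and that
\[
\delta^2\le\e\le\delta^{3/2},\qquad\text{so that}\quad \varrho:=\e/\delta\le\delta^{1/2}.
\]
The Dirichlet--Neumann operator is defined variationally: $\langle G(\eta)\psi,\psi\rangle$ is the least Dirichlet energy in the fluid of a function equal to $\psi$ at the surface. Set
\[
\mathcal B(\eta)=\frac{G(\eta)+\nabla\eta\cdot\nabla}{1+|\nabla\eta|^2},\quad B=\mathcal B(\eta)\psi,\quad V=\nabla\psi-B\nabla\eta,\quad a=1+\partial_tB+V\cdot\nabla B .
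\]
The Zakharov formulation for $\Xi=(\eta,\psi)$ is
\begin{equation}\tag{$S_0$}\label{S0}
\partial_t\Xi=F(\Xi):=\Big(G(\eta)\psi,\ -\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)B^2\Big).
\end{equation}

We use the local theory in the following form. Data in $H^\infty$ with $|\eta|\le h_0/2$ and $a\ge1/2$ have a unique maximal $H^\infty$ solution. It continues as long as $|\eta|\le3h_0/4$, $a\ge1/4$, and $(\eta,\nabla\psi)$ stays bounded in $H^{k_0-1}$, for a fixed large integer $k_0$. This follows from \cite{ABZ2} and from the blow-up criterion \cite[Theorem 1.2]{dP}, which does not depend on the Sobolev index. These results are written on $\R^d$. Their proofs are the same on the torus; see also \cite{ABZ3}.

Let $G_0=G(0)$, $A=G_0^{1/2}$ and $R=\nabla A^{-1}$. The normalized unknown is
\[
U=(\zeta,p)=\e^{-1}(\eta,A\psi).
\]
On the torus we take $\eta$ with zero mean, and $A^{-1}$ acts on functions with zero mean. Put
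\[
|u|_k=\delta|u|_{H^k},\qquad |u|_{k,\infty}=|u|_{C^k}+|Ru|_{C^k}+|Au|_{C^k}.
\]
A profile of height one and width $1/\delta$ has $|u|_0\approx1$. For functions of time, put
\[
\|W\|_k=\sup_t\sum_{j\le k}\delta^{-j}|\partial_t^jW|_k,\qquad
\|W\|_{k,\infty}=\sup_t\sum_{j\le k}\delta^{-j}|\partial_t^jW|_{k,\infty},
\]
\[
\sn W_k=\|W\|_k+\|W\|_{k,\infty}+\e^{-1}\|G_0W\|_k .
\]

\begin{definition}
Let $\Xi_0\in H^\infty$, and let $U_j=\partial_t^jU(0)$ be computed from \eqref{S0}. The data are \emph{prepared to order $N$ with constant $K$} if the expression $\sn U_N$, evaluated at $t=0$ only, is at most $K$.
\end{definition}

Over a flat bottom, the usual data $(\e\zeta_0(\delta x),\e\delta^{-1}\varphi_0(\delta x))$ with smooth profiles are prepared. Over a rough bottom, the velocity of a long wave oscillates in $x$, and it is the slow variation in time that characterizes a long wave. Proposition \ref{prep} shows that every linear long wave is within $O(\e)$ of prepared data. Since the $U_j$ are smooth functions of the data, perturbations of size $\delta^M$ in $H^M$, with $M=M(N)$ large, preserve the condition up to a change of $K$.

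\subsection*{Organization of the paper}

Section 1 collects the properties of the Dirichlet--Neumann operator. In Section 2 we construct slow approximate solutions of any order and derive the Boussinesq system. Section 3 contains the wave action estimate for the linearized equations. Sections 4 and 5 treat the two regimes, and each ends with its main theorem.

\section{The Dirichlet--Neumann operator over a rough bottom}

\subsection{Structure of the operator}

Call an operator smoothing if it is bounded from $H^{-s}$ to $H^s$ for all $s$. Let $\cO^m$ be the space of sums of a smoothing operator and a classical pseudodifferential operator of order $m$, with bounds uniform in $x$ and an expansion in steps of one. An element of $\cO^m$ with zero principal symbol lies in $\cO^{m-1}$. An elliptic element of $\cO^0$ that is invertible on $L^2$ has its inverse in $\cO^0$, as one sees by composing with a parametrix on both sides. All bounds below are uniform in $\delta$, and each involves only finitely many derivatives of the coefficients.

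\begin{lemma}\label{DN}
Let $\eta$ be bounded in $C_b^\infty$ and small in $C^1$.
\begin{enumerate}
\item[(i)] $\langle G(\eta)\psi,\psi\rangle\approx\langle|D|\tanh|D|\,\psi,\psi\rangle$.
\item[(ii)] $G(\eta)$ is bounded in $\cO^1$, with principal symbol
\[
\lambda=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}.
\]
Moreover $G(\eta)=\mathcal T(\eta)\cdot\nabla$ with $\mathcal T(\eta)$ bounded in $\cO^0$, and $G_0-|D|$ is smoothing.
\item[(iii)] $dG(\eta)[\dot\eta]\psi=-G(\eta)(\dot\eta B)-\nabla\cdot(\dot\eta V)$. Equivalently,
\[
dG(\eta)[\dot\eta]=\nabla^*\dot\eta\nabla-\mathcal B^*\dot\eta(1+|\nabla\eta|^2)\mathcal B,
\]
and the symbol of order two of this operator vanishes.
\item[(iv)] Let $G(\eta,\vartheta)$ be the operator for the bottom $h(\cdot+\vartheta)$. For each $s\ge0$ there is $k$ such that $G(\eta,\vartheta)$, acting from $\{\nabla\psi\in H^s\}$ to $H^s$, is analytic near the origin of $C_b^k\times\R^2$.
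\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compare the Dirichlet energy with those for the flat bottoms $h_0$ and $h_1$.

For (ii), the classical factorization of the Laplacian near a smooth boundary \cite[Ch.~7]{Ta} gives an extension of $\psi$ that is supported near the surface and harmonic up to a smoothing error. Its normal derivative is a classical operator with principal symbol $\lambda$. For $\eta=0$ this operator is $|D|$. The exact extension differs from this one by a variational solution with a smooth source and zero trace at the surface. That solution is smooth near the surface, whatever the bottom is.

If $\hat\psi$ is supported in $|\xi|\le2$, use instead the extension independent of $z$. The same argument gives $|G\psi|_{H^s}\lesssim|\nabla\psi|_{L^2}$. This yields the factorization through $\nabla$.

For (iv), use the map $(x,z)\mapsto(x-c_1(z)\vartheta,\ z+c_2(z)\eta(x))$. Here $c_1=1$ for $z\le-3h_0/4$ and $c_1=0$ for $z\ge-h_0/2$, while $c_2$ is supported in $z>-h_0/2$ with $c_2(0)=1$. We obtain an elliptic problem on the rest domain. Its coefficients are analytic in $(\eta,\vartheta)$ and constant below $z=-h_0$. Solve it by a Neumann series in the energy space, and use elliptic regularity near the surface.

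The first formula in (iii) is the shape derivative formula of \cite{La}; see \cite{ABZ1} for rough bottoms. The second follows by substituting $G\psi=(1+|\nabla\eta|^2)B-\nabla\eta\cdot\nabla\psi$. The principal symbol of $\mathcal B$ has squared modulus $|\xi|^2/(1+|\nabla\eta|^2)$, which gives the cancellation.
\end{proof}

\begin{lemma}\label{powers}
The norms $|(1+G_0)^su|_{L^2}$ and $|u|_{H^s}$ are equivalent. Let $\Omega_m=(G_0+m^2)^{1/2}$ with $0\le m\le1$. For $\sigma>0$, $\Omega_m^\sigma$ is bounded in $\cO^{\sigma/2}$ with principal symbol $|\xi|^{\sigma/2}$. Also, $\nabla\Omega_m^{-1}$ is bounded in $\cO^{1/2}$.
\end{lemma}

\begin{proof}
The first claim follows from ellipticity and interpolation. It implies that bounded, compactly supported functions of $G_0$ are smoothing. For $-1<\beta<0$, write
\[
(1+G_0)^\beta=c_\beta\int_0^\infty t^\beta(t+1+G_0)^{-1}dt .
\]
By the resolvent identity, $(1+G_0)^\beta-(1+|D|)^\beta$ is smoothing. The same then holds for all real $\beta$.

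Expanding $(y+m^2)^{\sigma/2}$ in powers of $1+y$ at infinity gives the claim on $\Omega_m^\sigma$. It also handles $\nabla\Omega_m^{-1}1_{G_0>1}$. Finally, Lemma \ref{DN}(i) and (ii) give $|\nabla u|_{H^s}\lesssim|Au|_{L^2}+|G_0u|_{H^s}$. Hence $\nabla\Omega_m^{-1}1_{G_0\le1}$ is smoothing.
\end{proof}

\subsection{Long Bloch waves}

Let $\Phi_j$, $j=1,2$, minimize the Dirichlet energy in one cell of the rest domain, among functions such that $\Phi_j-x_j$ is periodic. Define
\[
v_j=\nabla\Phi_j(\cdot,0),\qquad \bH_{ij}=\frac1{4\pi^2}\int_{\rm cell}\nabla_{x,z}\Phi_i\cdot\nabla_{x,z}\Phi_j,\qquad \bN_{ij}=\operatorname{mean}(v_i\cdot v_j).
\]

\begin{lemma}\label{bloch}
There is $\lambda_0\in(0,1]$ such that the range of $\Pi:=1_{A\le\lambda_0}$ is spanned by Bloch waves $e_\kappa$, with $\kappa$ in a neighborhood $\mathcal K\subset\{|\kappa|<1/3\}$ of $0$. They satisfy $Ae_\kappa=\omega(\kappa)e_\kappa$, $\operatorname{mean}|e_\kappa|^2=1$ and $e_{-\kappa}=\bar e_\kappa$. Moreover $\omega(\kappa)\approx|\kappa|$ and
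\[
\omega(\kappa)^2=\kappa\cdot\bH\kappa+Q(\kappa)+O(|\kappa|^6),
\]
where $Q$ is a quartic form. In every $C^k$ norm,
\[
e^{-i\kappa\cdot x}e_\kappa=1+O(|\kappa|),\qquad e^{-i\kappa\cdot x}\nabla e_\kappa=i\textstyle\sum_j\kappa_jv_j+O(|\kappa|^2).
\]
\end{lemma}

\begin{proof}
Lemma \ref{DN}(i) holds for each quasi-momentum $\kappa$. By the min-max principle, the first eigenvalue of $G_0$ is comparable to $|\kappa|^2$, and the second is bounded below.

Integration along vertical segments controls the $L^2$ norm on the cell by the surface trace and $\partial_z\Phi$. So the form $\int|(\nabla+i\kappa)\Phi|^2+|\partial_z\Phi|^2+\int_{z=0}|\Phi|^2$ is coercive on periodic $H^1$ functions. It is polynomial in $\kappa$. Hence the simple first eigenvalue and its eigenfunction are analytic near $\kappa=0$. Conjugation shows that the eigenvalue is even. The first-order term of the eigenfunction solves the cell problem, which gives the expansions.
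\end{proof}

On the torus $\kappa$ ranges over $\delta\mathbb Z^2\setminus\{0\}$, so $A\gtrsim\delta$. In both geometries, the Cauchy--Schwarz inequality in $\kappa$ gives
\begin{equation}\label{bern}
|1_{A\le\lambda}u|_{k,\infty}\lesssim\lambda|u|_{L^2}\qquad(0<\lambda\le\lambda_0).
\end{equation}
We sum \eqref{bern} over dyadic pieces of the spectrum, and use the Sobolev embedding above $\lambda_0$. This proves the following.

\begin{corollary}\label{emb}
We have
\[
|u|_{k,\infty}\lesssim\delta^{-1}|u|_{k+3}\qquad\text{and}\qquad |u|_{k,\infty}\lesssim|u|_0+\delta^{-2}|G_0u|_{k+3}.
\]
On the torus, for $1\le\mu\le1/\delta$,
\begin{equation}\label{disp}
|RA^{-1}u|_{C^k}\lesssim\delta^{-1}\big(\mu|u|_0+\mu^{-1}\delta^{-1}|Au|_{k+3}\big).
\end{equation}
On the plane, $|RA^{-1}1_{A>\e}u|_{C^k}\lesssim\delta^{-1}|\log\delta|^{1/2}|u|_{k+3}$.
\end{corollary}

\section{Slow approximate solutions and the Boussinesq system}

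In this section each estimate loses finitely many derivatives in $t$ and $x$, and we use finitely many estimates. We therefore omit the index of the norms. The notation $W=O(\rho)$ means $\|W\|_k\lesssim\rho$ for $k$ as large as needed, provided the hypotheses hold to a high enough order. On the torus we work modulo constants.

\subsection{The equations for $U$}

Let $\cA(U^1,U^2)=(AU^2,-AU^1)$. This operator is skew-adjoint, and $e^{t\cA}$ is uniformly bounded on each $H^s$. Let $\mathfrak B_s=\mathcal B(s\e\zeta)A^{-1}$, so that $\mathfrak B_0=A$. By Lemma \ref{DN}(iii), \eqref{S0} becomes
\begin{equation}\label{U}
\partial_tU=\cA\big(U+\e f(U)\big),
\end{equation}
where
\begin{align*}
f^1&=\tfrac12|Rp|^2-\tfrac12(1+\e^2|\nabla\zeta|^2)(\mathfrak B_1p)^2,\\
f^2&=R^*(\zeta Rp)-\int_0^1\mathfrak B_s^*\big(\zeta(1+s^2\e^2|\nabla\zeta|^2)\mathfrak B_sp\big)\,ds .
\end{align*}
Setting $\e=0$ gives a quadratic map $f_2$. It is the gradient of $\frac12\int\zeta(|Rp|^2-(Ap)^2)$, so $f_2'(U)$ is symmetric.

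By Corollary \ref{emb}, if $W=O(\e)$ then $\|W\|_\infty\lesssim\varrho$ and $\sn W\lesssim1$.

\begin{lemma}\label{nl}
We have $\|f_2'(U)W\|\lesssim\|U\|_\infty\|W\|$. If $\sn U+\sn{U'}\lesssim1$, then
\[
(f-f_2)(U)=O(\e),\qquad\|(f-f_2)(U)-(f-f_2)(U')\|\lesssim\varrho\|U-U'\| .
\]
\end{lemma}

\begin{proof}
For the first bound, put $\zeta$, $Rp$ or $Ap$ in the uniform norm in each product.

By Lemma \ref{DN}(ii) and (iii), $\mathcal B(\eta)A^{-1}$ and its derivatives in $\eta$ are operators of finite order, with bounds involving only $C^k$ norms. So $\partial_t^j(\mathfrak B_s-A)$ has size $\e\delta^j$. Its Lipschitz constant in $\zeta$ is $O(\e)$ for the uniform norms, and hence $O(\varrho)$ for the norms $\|\cdot\|$. In particular $(\mathfrak B_s-A)p$ is $O(\e)$, and it has size $\varrho$ in the uniform norms.

Every term of $f-f_2$ contains $\mathfrak B_s-A$, its adjoint, or $\e^2|\nabla\zeta|^2$. The two remaining bounds follow by the product rule.
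\end{proof}

\begin{lemma}\label{basic}
Let $\Gamma(t)$ be symmetric on the range of $\Pi$, with $\|\Gamma\|+\delta^{-1}\|\partial_t\Gamma\|\le\Lambda$ and $\e\Lambda\le1/2$. Suppose that $\partial_tW=\cA(W+\e\Gamma W+g)+r$ in this range. Then, with an absolute constant $C$,
\[
\sup_{[0,t]}|W|_0\le Ce^{C\Lambda\e\delta t}\Big(|W(0)|_0+\sup_{[0,t]}|g|_0+\int_0^t\big(|\partial_tg|_0+|r|_0\big)\Big).
\]
\end{lemma}

\begin{proof}
The derivative of $\frac12\langle(1+\e\Gamma)W,W\rangle+\langle g,W\rangle$ equals
\[
\tfrac\e2\langle\partial_t\Gamma W,W\rangle+\langle\partial_tg,W\rangle+\langle r,W+\e\Gamma W+g\rangle .
\]
Gronwall's lemma gives the result.
\end{proof}

We shall also use that a solution of $\partial_tW=\cA(W+g)$ satisfies
\begin{equation}\label{duh}
(W+g)(t)=e^{(t-t_0)\cA}(W+g)(t_0)+\int_{t_0}^te^{(t-t')\cA}\partial_tg(t')\,dt' .
\end{equation}

\subsection{Prepared data and approximate solutions}

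\begin{proposition}\label{prep}
For every $N$ there is $N'$ with the following property. Let $Y\in H^\infty\times AH^\infty$ satisfy $|A^jY|_0\le K\delta^j$ for $j\le N'$, with zero mean on the torus. Then there are data prepared to order $N$, with a constant $C=C(K)$, such that $|U_j-\cA^jY|_N\le C\e\delta^j$ for $j\le N$.
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ near $-1$ and to $1$ near $0$. On $[-1/\delta,0]$, put $U^{(0)}=e^{t\cA}Y$ and
\[
U^{(n+1)}(t)=e^{t\cA}Y+\e\int_{-1/\delta}^te^{(t-t')\cA}\cA\,\chi(\delta t')f(U^{(n)}(t'))\,dt' .
\]
Corollary \ref{emb} gives $\sn{U^{(0)}}\lesssim1$. By \eqref{duh} and Lemma \ref{nl}, $U^{(n+1)}-U^{(n)}=O(\e^{n+1})$. So $U^{(n)}-U^{(0)}=O(\e)$, and near $t=0$ the function $U^{(n)}$ solves \eqref{U} up to $O(\e^{n+1})$.

Take $U_0=U^{(N)}(0)$. By induction on $j$, $U_j$ differs from $\partial_t^jU^{(N)}(0)$ by at most $C\e^{N+1}\le C\e\delta^N$.
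\end{proof}

\begin{proposition}\label{app}
For all $k$ and $M$ there is $N$ such that, for every $K$, there are $T\in(0,1]$ and $C$ with the following property. For data prepared to order $N$ with constant $K$, and small $\delta$, there is a smooth $U^a$ on $[0,T/(\e\delta)]$ such that
\[
\partial_tU^a=\cA(U^a+\e f(U^a)-g),\qquad\sn{U^a}_k\le C,\qquad\|g\|_k\le\delta^M,
\]
and $\partial_t^jU^a(0)=U_j$ for $j\le k$. Moreover $\|U^a-\bar U\|_k\le C\e$, where $\bar U=\Pi\bar U$ satisfies $\sn{\bar U}_k\le C$ and
\begin{equation}\label{gal}
\partial_t\bar U=\cA\big(\bar U+\e\Pi f_2(\bar U)+g^\flat\big),\qquad\bar U(0)=\Pi U_0,\qquad g^\flat=O(\e^2).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the leading term.} Let $U^\flat=\chi(\delta t)\sum_{j\le N}U_jt^j/j!$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Then $\sn{U^\flat}\lesssim1$, so $(1-\Pi)U^\flat=O(\e)$. Put
\[
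g^\flat=\e\Pi\big(f(U^\flat)-f_2(\Pi U^\flat)\big)=O(\e^2).
\]
Then \eqref{gal} is an ordinary differential equation in the range of $\Pi$, where all Sobolev norms are equivalent. By induction on $j$, the derivatives $\bar U_j=\partial_t^j\bar U$ equal $\Pi U_j$ at $t=0$, for $j\le N$. Fix a large $m\le N$ and set
\[
X=\sum_{j\le m}\delta^{-j}|\bar U_j|_0,\qquad X_\infty=\sum_{j\le m-2}\delta^{-j}|\bar U_j|_{0,\infty} .
\]
Let $\gamma_j=\partial_t^j(\e\Pi f_2(\bar U)+g^\flat)$. Then $|\gamma_j|_0\lesssim\e\delta^j(1+XX_\infty)$ for $j<m$. The equation gives
\[
\cA^2(\bar U_j+\gamma_j)=\bar U_{j+2}-\cA\gamma_{j+1}.
\]
Apply the second inequality of Corollary \ref{emb} to $\bar U_j+\gamma_j$, and the first to $\gamma_j$. This gives $X_\infty\lesssim X+\varrho(1+XX_\infty)$. So, as long as $X\le C_0K$ and $\delta$ is small, we have $X_\infty\lesssim1$. The same argument gives $\sn{\bar U}\lesssim1$.

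Now apply Lemma \ref{basic} to each $\bar U_j$. For $j=0$ take $\Gamma=\frac12\Pi f_2'(\bar U)\Pi$. For $j\ge1$ take $\Gamma=\Pi f_2'(\bar U)\Pi$. The source $g$ consists of $\partial_t^jg^\flat$ and of terms $\e\Pi f_2'(\bar U_l)\bar U_{j-l}$ with $1\le l\le j-1$. Its time derivative involves $\bar U_i$ only for $i\le j$. Putting the factor of lower index in the uniform norm, we get $|g|_0+\delta^{-1}|\partial_tg|_0\lesssim\e\delta^j$. If $C_0$ is a large absolute constant and $T$ is small, the bound $X\le C_0K$ therefore improves, and it holds on $[0,T/(\e\delta)]$.

\emph{Step 2: a linear problem.} Fix $\Gamma=\Pi f_2'(\bar U)\Pi$. Let $g$ vanish to high order at $t=0$, and solve $\partial_tW=\cA(W+\e\Gamma W+g)$ with $W(0)=0$. Then $W$ vanishes to the same order, and
\begin{equation}\label{lin}
\|\Pi W\|\lesssim\e^{-1}\|\Pi g\|,\qquad\|(1-\Pi)W\|\lesssim\|(1-\Pi)g\| .
\end{equation}
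The first bound follows from Lemma \ref{basic}, applied to $\partial_t^j\Pi W$ by induction on $j$. For the second, integrate by parts twice more in \eqref{duh}, using that $\cA$ is invertible on the range of $1-\Pi$. The remaining integral involves $\partial_t^3g$, and $\delta^3t\le1$.

\emph{Step 3: corrections.} Put $U^{[1]}=\bar U+(1-\Pi)U^\flat$. It solves $\partial_tU^{[n]}=\cA(U^{[n]}+\e f(U^{[n]})-g_n)$ for $n=1$, with
\begin{align*}
\Pi g_1&=\e\Pi\big(f(U^{[1]})-f_2(\bar U)\big)-g^\flat=O(\e^2),\\
(1-\Pi)g_1&=(1-\Pi)\big(U^\flat+\e f(U^{[1]})\big)-\cA^{-1}(1-\Pi)\partial_tU^\flat=O(\e).
\end{align*}
Since $U^{[1]}$ has the derivatives $U_j$ at $t=0$, the function $g_1$ vanishes there to order $N-1$.

Given $U^{[n]}$, let $W$ solve the problem of Step 2 with $g=g_n$, and put $U^{[n+1]}=U^{[n]}+W$. The new residual is
\[
g_{n+1}=\e\big(f(U^{[n+1]})-f(U^{[n]})-\Gamma W\big).
\]
It vanishes to the same order at $t=0$. Let $\alpha_n=\e^{-1}\|\Pi g_n\|$ and $\beta_n=\|(1-\Pi)g_n\|$. Suppose that $\alpha_n+\beta_n\lesssim\e$ and $U^{[n]}-\bar U=O(\e)$. Then $W=O(\e)$, and Lemma \ref{nl} gives
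\[
f(U^{[n+1]})-f(U^{[n]})=f_2'(\bar U)W+O(\varrho\|W\|).
\]
With \eqref{lin}, we obtain
\[
\alpha_{n+1}\lesssim\varrho\alpha_n+\beta_n,\qquad\beta_{n+1}\lesssim\e(\alpha_n+\beta_n).
\]
So the assumptions propagate, and $\alpha_n+\beta_n/\delta\lesssim\varrho^n$. Take $U^a=U^{[n]}$ with $n=2M+2$.
\end{proof}

We return to the physical unknowns by setting
\[
\eta^a=\e\zeta^a,\qquad\psi^a=\psi_0-\e\int_0^t\big(\zeta^a+\e f^1(U^a)-g^1\big)dt' .
\]
Then $A\psi^a=\e p^a$, and $\Xi^a=(\eta^a,\psi^a)$ solves \eqref{S0} up to a residual of size $\delta^M$ in Sobolev norms. Also, for as many $j$ and $k$ as needed,
\begin{equation}\label{phys}
|\partial_t^j(\eta^a,B^a,V^a)|_{C^k}\lesssim\e\delta^j,\qquad|(\eta^a,\nabla\psi^a)|_{H^k}\lesssim\varrho,\qquad\|A\zeta^a\|_k\lesssim\delta .
\end{equation}
The last bound comes from the equation for $p^a$.

\subsection{Derivation of a homogenized Boussinesq system}

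In the long-wave variables $\tau=\delta t$, $X=\delta x$, and with $\tilde u=\nabla\tilde\varphi$, the system is
\begin{equation}\tag{$\mathcal B_{\rm hom}$}\label{Bh}
\left\{\begin{aligned}
&\partial_\tau\tilde\zeta+\nabla\cdot\big((\bH+\e\tilde\zeta\,\bN)\tilde u\big)-\delta^2Q(D)\tilde\varphi=0,\\
&\partial_\tau\tilde u+\nabla\tilde\zeta+\tfrac\e2\nabla(\tilde u\cdot\bN\tilde u)=0 .
\end{aligned}\right.
\end{equation}
For $h=1$ we have $\bH=\bN=I$ and $Q=-|\kappa|^4/3$. With $\e=\delta^2$, this is the system $(\mathcal B_1)$ of \cite{Ch} for a flat bottom.

We call a family $(\tilde\zeta,\tilde\varphi)$ of $H^\infty$ functions \emph{consistent} if two conditions hold. First, $(\tilde\zeta,\tilde u)$ is bounded in $W^{1,\infty}([0,T_1/\e];H^s)$ for a large $s$. Second, it solves \eqref{Bh} with a residual $O(\e\delta)$ in $L^\infty L^2$. On the torus we also require $\tilde\zeta$ to have zero mean.

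Let $\mathcal L$ be the partial isometry that replaces $e^{i\kappa\cdot x}$ by $e_\kappa$ for $\kappa\in\mathcal K$, and by $0$ otherwise. Then $A\mathcal L=\mathcal L\omega(D)$. The \emph{lift} of the family is
\[
\tilde U=\mathcal L\big(\tilde\zeta(\delta t,\delta\cdot),\ \delta^{-1}\omega(D)[\tilde\varphi(\delta t,\delta\cdot)]\big).
\]
Note that $\tilde U(0)$ satisfies the hypothesis of Proposition \ref{prep}.

\begin{proposition}\label{hom}
In Proposition \ref{app}, suppose that $|U_0-\tilde U(0)|_0\lesssim\delta$. Then $|U^a-\tilde U|_k\lesssim\delta$ for $t\le\min(T,T_1)/(\e\delta)$.
\end{proposition}

\begin{proof}
On lifted functions $(\mathcal Lw,A\mathcal L\varphi)$, the form $\int\zeta(|Rp|^2-(Ap)^2)$ is a trilinear Fourier multiplier in $(w,\varphi,\varphi)$. No other harmonics interact, because $|\kappa|<1/3$ on $\mathcal K$. By Lemma \ref{bloch}, the multiplier is
\begin{multline*}
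\operatorname{mean}\Big(e_{-\kappa-\kappa'}\big(\nabla e_\kappa\cdot\nabla e_{\kappa'}-\omega(\kappa)^2\omega(\kappa')^2e_\kappa e_{\kappa'}\big)\Big)\\
=-\kappa\cdot\bN\kappa'+O\big(|\kappa||\kappa'|(|\kappa|+|\kappa'|)\big).
\end{multline*}
We use Young's inequality in $\kappa$ and the bound $|\kappa'|\le|\kappa|+|\kappa+\kappa'|$. The part of a profile outside $\mathcal K$ is $O(\delta^s)$. With the profiles evaluated at $(\delta t,\delta x)$, we get
\[
\Pi f_2(\tilde U)=\mathcal L\Big(\tfrac12\tilde u\cdot\bN\tilde u,\ -\omega(D)^{-1}\nabla_x\cdot(\tilde\zeta\bN\tilde u)\Big)+\rho,
\]
where $|\rho|_0+\delta^{-1}|\partial_t\rho|_0\lesssim\delta$. The term $O(|\kappa|^6)$ in $\omega^2$ contributes $O(\delta^5)$ to the first equation. Consistency therefore gives
\[
\partial_t\tilde U=\cA\big(\tilde U+\e\Pi f_2(\tilde U)-\e\rho\big)+r,\qquad|r|_0\lesssim\e\delta^2 .
\]
By Corollary \ref{emb}, $|\tilde U|_{0,\infty}+\delta^{-1}|\partial_t\tilde U|_{0,\infty}\lesssim1$. Subtract this equation from \eqref{gal}, and apply Lemma \ref{basic} with $\Gamma=\frac12\Pi f_2'(\bar U+\tilde U)\Pi$.
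\end{proof}

\section{The linearized equations and the wave action}

Let $\Xi(t)$ be any smooth state, and let $\cM(\dot\eta,\dot\psi)=(\dot\eta,\dot\psi-B\dot\eta)$ be the good unknown. Lemma \ref{DN}(iii) gives the identity of \cite{La}:
\begin{equation}\label{good}
\cM\big(\partial_t-dF(\Xi)\big)=(\partial_t-L)\cM,
\end{equation}
where
\[
L(u,\theta)=\big(G(\eta)\theta-\nabla\cdot(Vu),\ -au-V\cdot\nabla\theta\big).
\]
The energy of this system can grow at the rate $|\nabla V|\sim\e$. We show that the wave action grows only at the rate $\e\delta$. Put $\cX=H^{-1/4}\times H^{1/4}$ and $\Omega=(G_0+\delta^6)^{1/2}$.

\begin{proposition}\label{action}
There is $k_1$ with the following property. Suppose that, on a subinterval of $[0,1/(\e\delta)]$ starting at $0$,
\begin{equation}\label{coef}
|(\eta,V,a-1)|_{C^{k_1}}\lesssim\e,\qquad|\partial_t(\eta,V,a)|_{C^{k_1}}\lesssim\e\delta .
\end{equation}
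Let $(\partial_t-L)(u,\theta)=H$, with all functions smooth. There is a complex unknown $w$, obtained from $\Omega^{-1/2}u+i\Omega^{1/2}\theta$ by a real-linear map that is $1+O(\e)$ on $L^2$ and $H^1$, such that
\begin{equation}\label{w}
\partial_tw=\mathcal Gw+E\bar w+O(\e\delta)w+\tilde H .
\end{equation}
Here $\mathcal G$ is skew-adjoint, and $\mathcal G+V\cdot\nabla$ and $E$ are bounded families of pseudodifferential operators of orders $1/2$ and $-1/2$, up to smoothing terms. The term $O(\e\delta)$ is an operator on $L^2$, and $|\tilde H|_{L^2}\lesssim\delta^{-3/2}|H|_\cX$. Moreover
\begin{gather}
|w(t)|_{L^2}\lesssim|w(0)|_{L^2}+\int_0^t|\tilde H|_{L^2},\label{west}\\
|(u,\theta)(t)|_\cX\lesssim\delta^{-3}\Big(|(u,\theta)(0)|_\cX+\int_0^t|H|_\cX\Big).\label{Xest}
\end{gather}
\end{proposition}

\begin{proof}
Let $Z=(\Omega^{-1/2}u,\Omega^{1/2}\theta)$. By Lemma \ref{powers}, $|Z|_{L^2}$ and $|(u,\theta)|_\cX$ are equivalent up to factors $\delta^{-3/2}$. So \eqref{Xest} follows from \eqref{west}. We omit the source in the computations.

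Write $J\in\cO_\e^m$ if $J/\e$ and $\partial_tJ/(\e\delta)$ are bounded in $\cO^m$, and put
\[
\cI^m=\Omega^{1/2}\,\cO_\e^{m-1/2}\,\Omega^{1/2}.
\]
These classes are stable under adjoints. They satisfy $\cI^m\cI^{m'}\subset\cI^{m+m'}$ and $\Omega\cI^m+\cI^m\Omega\subset\cI^{m+1/2}$. An element of $\cI^m$ with zero principal symbol lies in $\cI^{m-1}$. The outer factors record a vanishing at low frequencies, which is needed in Step 3.

We have $G(\eta)-G_0=\int_0^1dG(s\eta)[\eta]\,ds$ and $\partial_tG(\eta)=dG(\eta)[\partial_t\eta]$. Lemmas \ref{DN} and \ref{powers} then give $\Omega^{-1}(G(\eta)-G_0)\Omega^{-1}\in\cO_\e^0$ and $V\cdot\nabla\Omega^{-1}\in\cO_\e^{1/2}$. Also $\delta^6\Omega^{-1}\le\delta^3\le\e\delta$. Hence
\begin{equation}\label{ham}
\partial_tZ=\begin{pmatrix}W&P\\-P'&-W^*\end{pmatrix}Z+O(\e\delta)Z .
\end{equation}
The three operators are real. The operators $P,P'\in\Omega+\cI^{1/2}$ are symmetric, and $W\in\cI^1$. Their principal symbols are $\lambda|\xi|^{-1/2}$, $a|\xi|^{1/2}$ and $-iV\cdot\xi$. We make two changes of unknown that preserve the form \eqref{ham}. Their time derivatives are absorbed in $O(\e\delta)$.

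\emph{Step 1.} Take a real $\mathcal Q=1+\Omega^{1/2}J\Omega^{1/2}\in1+\cI^0$ with principal symbol $(a|\xi|/\lambda)^{1/4}$. Then
\[
\mathcal Q^{-1}=1-\Omega^{1/2}J(1+\Omega J)^{-1}\Omega^{1/2}\in1+\cI^0 .
\]
Replace $Z$ by $(\mathcal Q^*Z^1,\mathcal Q^{-1}Z^2)$. The new operators are $\mathcal Q^*P\mathcal Q$, $\mathcal Q^{-1}P'\mathcal Q^{*-1}$ and $\mathcal Q^*W\mathcal Q^{*-1}$. Now $P$ and $P'$ both have principal symbol $\sqrt{a\lambda}$. So $P-P'\in\cI^{-1/2}$, and $W+W^*\in\cI^0$.

\emph{Step 2.} Let $2c$ be the principal symbol of $W+W^*$. It is real and even in $\xi$. Take a real symmetric $C\in\cI^{-1/2}$ with principal symbol $-c/\sqrt{a\lambda}$, and replace $Z^1$ by $Z^1-CZ^2$. Then $P'$ is unchanged, while $W$ and $P$ become
\[
W+CP'\qquad\text{and}\qquad P+WC+CW^*+CP'C .
\]
The principal symbol of $WC+CW^*$ vanishes. So we still have $P-P'\in\cI^{-1/2}$, and now $W+W^*\in\cI^{-1}$.

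\emph{Step 3.} The unknown $w=Z^1+iZ^2$ satisfies \eqref{w}, with
\[
\mathcal G=\tfrac12(W-W^*)-\tfrac i2(P+P'),\qquad E=\tfrac12(W+W^*)+\tfrac i2(P-P').
\]
The operator $\mathcal G+i\Omega$ has order $1$ and size $\e$. Moreover $E=\Omega^{1/2}E_0\Omega^{1/2}$, where $E_0$ and $\partial_tE_0$ have order $-1$ and sizes $\e$ and $\e\delta$. Define
\[
\mathcal Y=\int_0^\infty e^{-s\Omega}Ee^{-s\Omega}\,ds,\qquad\text{so that}\qquad\Omega\mathcal Y+\mathcal Y\Omega=E .
\]
By the spectral theorem, $\int_0^\infty|\Omega^{1/2}e^{-s\Omega}f|_{H^\sigma}^2ds\approx|f|_{H^\sigma}^2$. Hence $\mathcal Y$ and $\partial_t\mathcal Y$ map $H^{-1}$ to $L^2$, with norms $O(\e)$ and $O(\e\delta)$.

Both $E$ and $\mathcal Y$ are symmetric for the bilinear pairing $(f,g)=\int fg$. Put
\[
\mathcal E=|w|_{L^2}^2-2\operatorname{Im}(\mathcal Y\bar w,\bar w)\approx|w|_{L^2}^2 .
\]
The first term contributes $2\operatorname{Re}(E\bar w,\bar w)$ to $\mathcal E'$. The part $i\Omega\bar w$ of $\partial_t\bar w$ cancels this contribution exactly, through the second term. All other terms are $O(\e\delta+\e^2)|w|_{L^2}^2$. Since $\e\le\delta$, we get $\mathcal E'\lesssim\e\delta\mathcal E+\mathcal E^{1/2}|\tilde H|_{L^2}$, which proves \eqref{west}.
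\end{proof}

Let $\Xi$ solve \eqref{S0} and put $r=\Xi-\Xi^a$. By \eqref{phys}, the state $\Xi^a$ satisfies \eqref{coef}. Enlarge $k_0$ so that Lemma \ref{DN}(iv) applies with room to spare. Taylor's formula and \eqref{good} at $\Xi^a$ show that, as long as $|r|_{H^{k_0}}\le\delta$,
\begin{equation}\label{rem}
|(\partial_t-L)\cM r|_\cX\lesssim|r|_{H^{k_0}}^2+\delta^M .
\end{equation}
Since $t\le\delta^{-3}$, it follows that
\begin{equation}\label{low}
|r(t)|_{H^{-1/4}}\lesssim\delta^{-3}|r(0)|_{H^{1/4}}+\delta^{-6}\Big(\sup_{[0,t]}|r|_{H^{k_0}}^2+\delta^M\Big).
\end{equation}

\section{The regime of moderate Stokes numbers}

In this section we assume
\begin{equation}\label{mod}
1\le S\le|\log\delta|\ \text{ on }\T,\qquad1\le S\le|\log\delta|^{1/2}\ \text{ on }\R^2 .
\end{equation}
Estimate \eqref{low} has a loss of derivatives. To close it, we need only a polynomial bound on a high norm.

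Fix a large integer $n\ge4k_0+1$. Let $\Xi$ be the solution with data $\Xi^a(0)$, on a time interval where
\begin{equation}\label{boot}
|r|_{H^{n-1/2}}\le\delta^{10}.
\end{equation}
For $n$ and $M$ large, the equations show that the first few time derivatives of $r$ are $O(\delta^{10})$ in the required $C^k$ norms. So $\Xi$ itself satisfies \eqref{coef}.

\subsection{Stretching of the surface}

\begin{lemma}\label{flow}
Let $X(t,t',\cdot)$ be the flow of $V$. If $T$ is small enough, then $|DX|\lesssim\delta^{-1}$. For each fixed $k$, and $n$ large, $|D^kX|\lesssim\delta^{-C_k}$ with $C_k$ depending only on $k$.
\end{lemma}

\begin{proof}
On the torus, let $\sigma=\e RA^{-1}\zeta^a$. By \eqref{disp} and \eqref{phys}, $|\sigma|_{C^2}\lesssim\varrho$. The equation for $\zeta^a$ gives
\begin{equation}\label{sigma}
\partial_t\sigma=\nabla\psi^a+\e^2Rf^2(U^a)-\e Rg^2 .
\end{equation}
Hence $|V-\partial_t\sigma|_{C^1}\lesssim\e^2/\delta$, by Corollary \ref{emb}. In the coordinate $y=x-\sigma(t,x)$, the particles move with velocity $V-\partial_t\sigma-V\cdot\nabla\sigma$. This is $O(\e^2/\delta)$ in $C^1$. So $|DX|\lesssim e^{C\e^2|t-t'|/\delta}\le e^{CTS}$.

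On the plane, let $\sigma=\e RA^{-1}1_{A>\e}\zeta^a$. Then $|\sigma|_{C^2}\lesssim\varrho|\log\delta|^{1/2}$. The omitted velocity $\e R1_{A\le\e}p^a$ is $O(\e^2/\delta)$ by \eqref{bern}. So $|DX|\lesssim\exp(CTS|\log\delta|^{1/2})$.

In both cases, choose $T$ with $CT\le1$. The higher derivatives follow by variation of constants, since $V$ has bounded derivatives and $t\le\delta^{-3}$.
\end{proof}

\subsection{A polynomial bound on high derivatives}

\begin{lemma}\label{top}
Under \eqref{boot}, we have $|\partial^\alpha\Xi|_{H^{-1/4}}\lesssim\delta^{-C_0}$ for $|\alpha|=n$. The exponent $C_0$ depends only on $n$.
\end{lemma}

\begin{proof}
Write $\Xi_\alpha=\partial^\alpha\Xi$, $\cP=\partial_t-dF(\Xi)$ and $\cP'=\partial_t-L$. A subscript $j$ on an operator denotes its commutator with $\partial_j$. Let $1_j$ be the unit multi-index.

\emph{Step 1: differentiating the equation.} The translate $\Xi(t,\cdot+\vartheta)$ solves \eqref{S0} for the bottom $h(\cdot+\vartheta)$. Differentiate this equation in $\vartheta$ at $\vartheta=0$, using Lemma \ref{DN}(iv). This gives
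\begin{equation}\label{faa}
\cP\Xi_\alpha+\sum_j\alpha_j\cP_j\Xi_{\alpha-1_j}=\rho_\alpha .
\end{equation}
Here $\rho_\alpha$ is a sum of derivatives of $F$ in $(\Xi,\vartheta)$, evaluated on functions $\Xi_\beta$ with $1\le|\beta|\le n-2$. In each term, all but one of these functions have $|\beta|\le n/2$.

By Lemma \ref{DN}(iii) and (iv), $dF$ is analytic with values in the operators from $H^{5/4}$ to $H^{1/4}$, for $(\eta,\nabla\psi)$ small in $H^{k_0-1}$. Put the factor of highest order in $H^{5/4}$ and the others in $H^{k_0}$. Then \eqref{boot} and \eqref{phys} give $|\rho_\alpha|_{H^{1/4}}\lesssim1$. The same formula at order $n-1$ gives $|\cP\Xi_{\alpha-1_j}|_{H^{1/4}}\lesssim1$.

\emph{Step 2: good unknowns.} Put
\[
W_\alpha=(u_\alpha,\theta_\alpha)=\cM\Xi_\alpha+\sum_j\alpha_j\cM_j\Xi_{\alpha-1_j},\qquad\mathcal N=\sup_t\sum_{|\alpha|=n}|W_\alpha|_\cX .
\]
Commuting \eqref{good} with $\partial_j$ gives $\cM_j\cP+\cM\cP_j=\cP'_j\cM+\cP'\cM_j$. Applying $\cM$ to \eqref{faa}, we obtain
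\[
\cP'W_\alpha+\sum_j\alpha_j\cP_j'\cM\Xi_{\alpha-1_j}=\cM\rho_\alpha+\sum_j\alpha_j\cM_j\cP\Xi_{\alpha-1_j}.
\]
The right-hand side is bounded in $\cX$. For $|\beta|=n-1$, write $\cM\Xi_\beta=(u,\theta)$. Then
\[
\cP_j'(u,\theta)=\big(\nabla\cdot(u\,\partial_jV)-[\partial_j,G]\theta,\ \ \partial_jV\cdot\nabla\theta+u\,\partial_ja\big).
\]
By \eqref{boot}, $u$ is bounded in $H^{1/2}$, and $\partial_k(u,\theta)-W_{\beta+1_k}$ is bounded in $\cX$. Also each $\theta_\alpha$ is bounded in $H^{-1/2}$. By interpolation,
\[
|\theta_\alpha|_{H^{-1/4}}+|\theta|_{H^{3/4}}\lesssim1+\mathcal N^{1/3}.
\]
Since $[\partial_j,G]\in\cO^1$, we conclude that, in $\cX$,
\begin{equation}\label{Wa}
\cP'W_\alpha+\sum_{j,k}\alpha_j(\partial_jV_k)W_{\alpha-1_j+1_k}=O(1+\mathcal N^{1/3}).
\end{equation}

\emph{Step 3: Lagrangian weights.} For a constant vector $c$, define $\ell$ by $\ell(t,X(t,0,x))=DX(t,0,x)c$. Then $(\partial_t+V\cdot\nabla)\ell=(\ell\cdot\nabla)V$. Put
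\[
W^\ell=\sum_{|\alpha|=n}\frac{n!}{\alpha!}\,\ell^\alpha W_\alpha .
\]
In $\cP'W^\ell$, the transport of the weights produces
\[
\sum_{|\beta|=n-1}\ \sum_{j,k}\frac{n!}{\beta!}\,\ell^\beta\ell_j(\partial_jV_k)W_{\beta+1_k}.
\]
The sum in \eqref{Wa} produces the same expression with the opposite sign. The only other new terms are $[G,\ell^\alpha]\theta_\alpha$, and $[G,\ell^\alpha]$ has order zero. By Lemma \ref{flow},
\[
|\cP'W^\ell|_\cX\lesssim\delta^{-C}(1+\mathcal N^{1/3}).
\]
Then \eqref{Xest} gives a bound of the same form for $|W^\ell|_\cX$.

By polarization, each $W_\alpha$ is a combination of finitely many $W^\ell$, with coefficients polynomial in the entries of $(DX)^{-1}$. So $\mathcal N\lesssim\delta^{-C}(1+\mathcal N^{1/3})$, with $C$ depending only on $n$. This bounds $\mathcal N$, and hence $|\Xi_\alpha|_{H^{-1/4}}$, by a power of $1/\delta$.
\end{proof}

\subsection{Long time existence and approximation}

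\begin{theorem}\label{thm1}
Let $h$ be any periodic bottom as in the introduction. For every $k$ there is $N$ such that, for every $K$, there are $T,C,\delta_0>0$ with the following property. Assume $\delta<\delta_0$ and \eqref{mod}. For all data prepared to order $N$ with constant $K$, the solution of \eqref{S0} exists on $[0,T/(\e\delta)]$ and satisfies $\sn U_k\le C$.

Moreover, let $(\tilde\zeta,\tilde\varphi)$ be a family consistent with \eqref{Bh} on $[0,T_1/\e]$. There are prepared data with $|U_0-\tilde U(0)|_0\lesssim\delta$. For all such data, and for $t\le\min(T,T_1)/(\e\delta)$,
\[
\Big|\frac{\eta(t)}\e-\tilde\zeta(\delta t,\delta\cdot)\Big|_0+\Big|\frac{\nabla\psi(t)}\e-\sum_j\tilde u_j(\delta t,\delta\cdot)\,v_j\Big|_0\lesssim\delta .
\]
\end{theorem}

\begin{proof}
Choose $n$ large in terms of $k$, and let $C_0$ be given by Lemma \ref{top}. Then choose $M$ large in terms of $k$, $n$ and $C_0$. Take $N$, $T$ and $\Xi^a$ from Proposition \ref{app}, and reduce $T$ as in Lemma \ref{flow}. We have $r(0)=0$. Consider the largest interval on which
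\[
|r|_{H^{-1/4}}\le\delta^{M-7},\qquad|r|_{H^{n-1/4}}\le\delta^{-C_0-1}.
\]
Since $n\ge4k_0+1$, interpolation gives, for $M$ large,
\begin{gather*}
|r|_{H^{k_0}}^2\le\delta^{\frac32(M-7)-\frac12(C_0+1)}\le\delta^M,\\
|r|_{H^{n-1/2}}\le\delta^{\frac{M-7}{4n}-C_0-1}\le\delta^{k+10}.
\end{gather*}
So \eqref{low} gives $|r|_{H^{-1/4}}\lesssim\delta^{M-6}$, and Lemma \ref{top} gives $|r|_{H^{n-1/4}}\lesssim\delta^{-C_0}$. Both assumptions improve for small $\delta$, and the continuation criterion holds. The solution therefore exists on $[0,T/(\e\delta)]$.

By the equations, $|\partial_t^jr|_{H^{k+4}}\lesssim\delta^{k+10}$ for $j\le k$. Thus $\sn{U-U^a}_k\lesssim\delta$. The second part follows from Propositions \ref{prep} and \ref{hom} and from the expansions of $e_\kappa$ and $\nabla e_\kappa$.
\end{proof}

\begin{remarks}\leavevmode
\begin{itemize}
\item Consistent families exist for all smooth Sobolev profiles. Project \eqref{Bh} on the frequencies $\delta|D|\le\kappa_0$, with $\kappa_0$ small. The Hessian of the Hamiltonian is then a positive symmetrizer, and the usual $H^s$ estimate holds up to a time $T_1/\e$. The projection creates a residual $O(\e\delta)$.
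\item The existence part uses the periodicity of the bottom only through \eqref{bern}. Proposition \ref{action} holds for every bottom between two horizontal planes.
\item The theorem says nothing about unprepared data, which contain short waves from the start.
\end{itemize}
\end{remarks}

\section{The regime of large Stokes numbers}

We now work on $\T$. We let $\delta\to0$ with $\e\le\delta^{3/2}$ and $S/|\log\delta|\to\infty$, and $o(1)$ refers to this limit. The bottom is
\begin{equation}\label{bottom}
h=1-\beta b,\qquad b(x)=\cos x_1+\cos2x_2,
\end{equation}
where $\beta>0$ is small and fixed.

\subsection{The drift of the surface particles}

\begin{lemma}\label{sink}
For small $\beta$, the field $\mathbf d=(v_2\cdot\nabla)v_1-(v_1\cdot\nabla)v_2$ has a zero $x_*$ at which the symmetric part of $D\mathbf d$ is negative definite.
\end{lemma}

\begin{proof}
After flattening the bottom, the cell solution is analytic in $\beta$. Write $\Phi_j=x_j+\beta\Phi_j'+\beta^2\Phi_j''+O(\beta^3)$. The coefficients are harmonic in $-1<z<0$, with $\partial_z\Phi_j'=\partial_z\Phi_j''=0$ at $z=0$. At $z=-1$,
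\[
\partial_z\Phi_j'=\partial_jb,\qquad\partial_z\Phi_j''=\nabla\cdot(b\nabla\Phi_j').
\]
Therefore
\[
\Phi_1'=\frac{\cosh z}{\sinh1}\sin x_1,\qquad\Phi_2'=\frac{\cosh2z}{\sinh2}\sin2x_2 .
\]
Let $m=\sqrt5$. Up to a function of $x_1$ in the first formula and a function of $x_2$ in the second,
\[
\Phi_1''|_{z=0}=\frac{\coth1}{m\sinh m}\sin x_1\cos2x_2,\qquad\Phi_2''|_{z=0}=\frac{4\coth2}{m\sinh m}\cos x_1\sin2x_2 .
\]
At the surface, $\Phi_1'$ depends only on $x_1$ and $\Phi_2'$ only on $x_2$. So neither contributes to $\mathbf d$ at orders one and two. Hence, in $C^1$,
\begin{align*}
\mathbf d&=\beta^2\nabla(\partial_2\Phi_1''-\partial_1\Phi_2'')|_{z=0}+O(\beta^3)\\
&=\beta^2\,\frac{4\coth2-2\coth1}{m\sinh m}\,\nabla(\sin x_1\sin2x_2)+O(\beta^3).
\end{align*}
The constant is positive, and $\sin x_1\sin2x_2$ has a nondegenerate maximum at $(\pi/2,\pi/4)$. The implicit function theorem concludes the proof.
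\end{proof}

Let $\kappa_\pm=\delta(1,\pm1)$. Since $h$ is even in $x_2$, we have $\omega(\kappa_+)=\omega(\kappa_-)=:\omega\approx\delta$. Consider the linear wave
\[
U^{\rm lin}=(-\partial_t\varphi,\ \omega\varphi),\qquad\varphi=\delta^{-1}\big(\cos\omega t\,\operatorname{Im}e_{\kappa_+}+\sin\omega t\,\operatorname{Im}e_{\kappa_-}\big).
\]
Apply Proposition \ref{prep} to $U^{\rm lin}(0)$, and then Proposition \ref{app}. This gives $\Xi^a$, with a residual of any prescribed order. Put
\[
\nu=\e^2/\omega,\qquad t_*=C_*|\log\delta|/\nu,
\]
where $C_*$ is fixed. Then $\e\delta t_*\approx C_*|\log\delta|/S=o(1)$, so $\Xi^a$ is defined on $[0,t_*]$.

\begin{lemma}\label{drift}
On $[0,t_*]$ there is a change of coordinates $y=y(t,x)$, equal to $x+o(1)$ in $C^k$ and with $\partial_ty$ bounded in $C^k$, in which the flow of $V^a$ reads $\dot y=\nu(\mathbf d(y)+o(1))$. The error is in $C^1$ on bounded sets.
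\end{lemma}

\begin{proof}
Apply \eqref{duh} to $U^a-U^{\rm lin}$ and its time derivatives. This gives $\|U^a-U^{\rm lin}\|_k\lesssim\e+\e\delta t_*=o(1)$.

Let $\sigma=\e RA^{-1}\zeta^a$ and $\mathbf b_\pm=\delta^{-1}\nabla\operatorname{Im}e_{\kappa_\pm}$. Use \eqref{phys} and \eqref{disp}, with $\mu\to\infty$ slowly. In $C^k$ we get
\begin{align*}
\sigma&=\frac\e\omega\big(\sin\omega t\,\mathbf b_+-\cos\omega t\,\mathbf b_-+o(1)\big),\\
\partial_t\sigma&=\e\big(\cos\omega t\,\mathbf b_++\sin\omega t\,\mathbf b_-+o(1)\big).
\end{align*}

Next we claim that $V^a-\partial_t\sigma=o(\nu)$ in $C^k$. By Lemma \ref{nl}, $f(U^a)-f_2(U^{\rm lin})$ is $o(1)$ in $|\cdot|_k$. So it contributes $o(\e^2/\delta)$ to \eqref{sigma}. The second component of $f_2(U^{\rm lin})$ is a sum of finitely many Bloch waves, each bounded in $|\cdot|_k$. The operator $R$ preserves quasi-momenta. The Sobolev embedding on one cell then shows that this term contributes $O(\e^2)$. Since $B^a\nabla\eta^a=O(\e^2)$, the claim follows.

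Consequently,
\[
(\partial_t+V^a\cdot\nabla)(x-\sigma)=\frac\nu2\big(\mathbf b_+\cdot\nabla\mathbf b_--\mathbf b_-\cdot\nabla\mathbf b_+\big)+\partial_t\sigma_2+o(\nu).
\]
Here $\sigma_2=O(\varrho^2)$ is the primitive of the terms in $\cos2\omega t$ and $\sin2\omega t$. Take $y=x-\sigma-\sigma_2$, and note that $V^a\cdot\nabla\sigma_2=o(\nu)$. By Lemma \ref{bloch}, $\mathbf b_\pm=v_1\pm v_2+O(\delta)$ on bounded sets. So the bracket above equals $2\mathbf d+O(\delta)$.
\end{proof}

\subsection{Failure of the uniform bounds}

\begin{theorem}\label{thm2}
Let $h$ be given by \eqref{bottom}. There is $s_0$ such that, for all $N$ and $L$, there are $K$ and $C$ with the following property. Let $\delta\to0$ with $\e\le\delta^{3/2}$ and $S/|\log\delta|\to\infty$. For small $\delta$ there are data on $\T$, prepared to order $N$ with constant $K$, whose smooth solution satisfies
\[
|\eta(t)|_{H^{s_0}}+|\nabla\psi(t)|_{H^{s_0-1}}\ge\delta^{-L}
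\]
at some time
\[
t\le C\,\frac{|\log\delta|}S\,\frac1{\e\delta}=o\Big(\frac1{\e\delta}\Big).
\]
\end{theorem}

\begin{proof}
Take $s_0=4k_0+1$, and let $M$ be large in terms of $N$ and $L$. Construct $\Xi^a$ as above, from data prepared to an order at least $N$, with residual $\delta^{2M}$.

By Lemmas \ref{sink} and \ref{drift}, there are $\rho,c>0$, depending only on the bottom, with the following property. Let $(y,\xi')$ be a trajectory of the Hamiltonian $V^a\cdot\xi$, written in the coordinate $y$, so that $\xi'=(D_xy)^{-T}\xi$. Then
\begin{equation}\label{mono}
\begin{aligned}
\tfrac d{dt}|\xi'|&\ge c\nu|\xi'|&&\text{if }|y-x_*|\le2\rho,\\
\tfrac d{dt}|y-x_*|&\le0&&\text{if }\rho\le|y-x_*|\le2\rho .
\end{aligned}
\end{equation}
Choose $C_*=(M+3)/c$ and $\Lambda=\delta^{-8}$. Let $\chi_0\neq0$ be a smooth bump supported in $|x-x_*|<\rho/2$. Our data are
\[
\Xi(0)=\Xi^a(0)+\big(0,\ \delta^M\chi_0(x)\cos(8\Lambda x_1)\big).
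\]
For $M$ large they are prepared to order $N$. Suppose that the norm in the statement stays below $\delta^{-L}$ on the part of $[0,t_*]$ where the solution exists. We derive a contradiction.

\emph{Step 1: the perturbation is almost linear.} Let $r=\Xi-\Xi^a$. As long as $|r|_{H^{-1/4}}\le\delta^{M-7}$, interpolation with $H^{s_0}$ gives
\[
|r|_{H^{k_0}}^2\lesssim\delta^{\frac32(M-7)-\frac L2}\le\delta^{M+10}.
\]
Since $|r(0)|_{H^{1/4}}\lesssim\delta^{M-2}$, estimate \eqref{low} gives $|r|_{H^{-1/4}}\lesssim\delta^{M-5}$. So these bounds persist. By the continuation criterion, the solution exists on all of $[0,t_*]$.

Let $w$ be the unknown of Proposition \ref{action} associated with $\cM r$, around $\Xi^a$. Then $|w(0)|_{L^2}\gtrsim\delta^M$. By \eqref{rem}, $\int_0^{t_*}|\tilde H|_{L^2}\lesssim\delta^{M+5}$. Hence \eqref{west} gives
\begin{equation}\label{wb}
|w(t)|_{L^2}\lesssim|w(0)|_{L^2}.
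\end{equation}
We also have $|w(t)|_{H^1}\lesssim\delta^{-2}|r|_{H^2}\lesssim\delta^{-2}$.

\emph{Step 2: the action moves to high frequencies.} Let $\chi_1$ be smooth and nonincreasing, equal to $1$ on $[0,\rho]$ and to $0$ beyond $2\rho$. Let $\chi_2$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ beyond $2$. Put
\[
m(t,x,\xi)=\chi_1(|y-x_*|)\,\chi_2\Big(\frac{|\xi'|}{\Lambda e^{c\nu t}}\Big),
\]
and let $m^w$ be its Weyl quantization. By \eqref{mono}, the derivative
\[
q=\partial_tm+V^a\cdot\nabla_xm-\big((DV^a)^T\xi\big)\cdot\nabla_\xi m
\]
of $m$ along the trajectories is nonnegative. The symbols $m$ and $q$ are bounded in $S^0$ and supported in $|\xi|\ge\Lambda/2$. So $\Lambda^\gamma m$ and $\Lambda^\gamma q$ are bounded in $S^\gamma$ for $\gamma\ge0$. The symbolic calculus then gives, as operators on $L^2$,
\[
\partial_tm^w+[m^w,\mathcal G]=q^w+O(\Lambda^{-1/2}),\qquad m^wE=O(\Lambda^{-1/2}).
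\]
The sharp G\aa rding inequality gives $q^w\ge-C\Lambda^{-1}$. By \eqref{w},
\[
\frac d{dt}\langle m^ww,w\rangle\ge-C(\Lambda^{-1/2}+\e\delta)|w|_{L^2}^2-C|\tilde H|_{L^2}|w|_{L^2}.
\]

Now $(\Lambda^{-1/2}+\e\delta)t_*=o(1)$. At $t=0$, up to a relative error $O(\e)$, the function $w$ is $i\Omega^{1/2}$ applied to the added wave packet. This packet is microlocalized where $m=1$, so $m^ww(0)=w(0)+o(|w(0)|_{L^2})$. With \eqref{wb}, we obtain
\[
\langle m^ww,w\rangle(t_*)\ge\tfrac12|w(0)|_{L^2}^2 .
\]
On the other hand, $\Lambda e^{c\nu t_*}m(t_*)$ is bounded in $S^1$. So the left-hand side is at most $C(\Lambda e^{c\nu t_*})^{-1}|w(t_*)|_{H^1}|w(0)|_{L^2}$. It follows that
\[
|w(t_*)|_{H^1}\gtrsim e^{c\nu t_*}\delta^M=\delta^{-3}.
\]
This contradicts the bound $|w|_{H^1}\lesssim\delta^{-2}$ of Step 1.
\end{proof}

\begin{remarks}\leavevmode
\begin{itemize}
\item Under the hypotheses of Theorem \ref{thm1}, with $k\ge s_0$, the same norm stays $O(\e/\delta)$. The two theorems thus identify $S\sim|\log\delta|$ as the sharp threshold for the class of periodic bottoms on $\T$.
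\item The mechanism is three-dimensional, since it needs two cell fields $v_1$ and $v_2$ that do not commute. It is absent over a flat bottom, where these fields are constant.
\item Theorem \ref{thm2} proves growth of a Sobolev norm. It does not prove that a singularity forms. We do not know the threshold for localized waves on $\R^2$.
\end{itemize}
\end{remarks}

\end{document}
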